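\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\braket}[2]{\langle #1|#2\rangle}

\title{Optimal Quantum Algorithm for $k$-distinctness\\ with Arbitrary $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum query complexity of the $k$-distinctness problem is known for every fixed $k$, up to a factor that depends on $k$. We determine it for all $2\le k\le n/2$, up to an absolute constant. In particular, it is $\Theta(k^{1/4}n^{3/4})$ once $k\ge 2\log\log n$, and it is sublinear whenever $k=o(n)$.

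The algorithm is based on a learning graph whose weights change continuously, and it needs no prior knowledge of the input. The matching lower bound holds already for alphabets of size $O(n/k)$.
\end{abstract}

\section{Introduction}
The {\em $k$-distinctness problem} asks whether some value occurs at least $k$ times in a string $x\in[m]^n$. For $k=2$, this is element distinctness, whose quantum query complexity is $\Theta(n^{2/3})$ \cite{AS,Amb}. For a fixed $k$, the quantum walk of Ambainis~\cite{Amb} uses $O(n^{k/(k+1)})$ queries. Belovs and Lee~\cite{BL} lowered this to $O(n^{1-\kappa})$, where
\[
\kappa=\frac{2^{k-2}}{2^k-1}=\frac14+\frac1{4(2^k-1)} .
\]
Their theorem has two restrictions. The number of values of each multiplicity must be approximately known in advance, and $k$ must be a constant.

The first restriction was removed by Belovs~\cite{Bel12}, and Jeffery and Zur~\cite{JZ} obtained the same exponent for time complexity. After the partial lower bounds of~\cite{BKT,MTZ}, Belovs~\cite{Bel26} proved that the exponent is optimal. Ambainis, Kokainis and Vihrovs~\cite{AKV} gave an elementary proof that works for alphabets of size $n$. Peng, Hou and Dong~\cite{PHD} found the complexity of the search problem for every prescribed list of bounded multiplicities.

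All these tight bounds keep the second restriction, and their hidden factors depend on $k$. Much less is known when $k$ grows. The case $k=\Theta(\log n)$ arises in the estimation of min-entropy~\cite{LW}, and we are not aware of any earlier algorithm that solves it in $o(n)$ queries. Mande, Thaler and Zhu~\cite{MTZ} showed that the approximate degree is $\widetilde O(n^{3/4})$ for polylogarithmic $k$, but an approximating polynomial does not give an algorithm.

\paragraph{Main theorem}
We remove both restrictions and find the exact dependence on $k$. All logarithms are binary.

\begin{thm}\label{thm:main}
Let $2\le k\le n/2$, and put
\[
d=\max\bigl\{1,\;k-\lceil\log\log n\rceil\bigr\},\qquad
T_*=\frac{d^{3/4}}{\sqrt k}\; n^{1-2^{k-2}/(2^k-1)} .
\]
The $k$-distinctness problem on $[m]^n$ can be solved with bounded error in $O(T_*)$ quantum queries. If $m\ge 3n/k$, then $\Omega(T_*)$ queries are necessary. The constants behind $O$ and $\Omega$ are independent of $k$, $n$ and $m$.
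\end{thm}

Table~\ref{tbl:regimes} spells out the formula. Its first row contains the known results for fixed $k$. There the exponent cannot be improved, and the theorem shows that the factor in front of it decreases as $1/\sqrt k$. The last row gives, for instance, $\Theta(n^{3/4}\log^{1/4}n)$ for $k=\log n$ and $\Theta(n^{7/8})$ for $k=\sqrt n$.

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|}
\hline
Range of $k$ & Query complexity\\
\hline
$2\le k\le\lambda$ & $\Theta(k^{-1/2}\,n^{1-\kappa})$\\
$\lambda<k<2\lambda$ & $\Theta((k-\lambda)^{3/4}\,k^{-1/2}\,n^{3/4})$\\
$2\lambda\le k\le n/2$ & $\Theta(k^{1/4}\,n^{3/4})$\\
\hline
\end{tabular}
\caption{The complexity of $k$-distinctness, with $\lambda=\lceil\log\log n\rceil$.}
\label{tbl:regimes}
\end{table}

\paragraph{Techniques}
From~\cite{BL} we take learning graphs~\cite{BelLG} whose weights depend on the loaded values, the cut argument that turns flows into adversary vectors, and the idea of favouring vertices rich in equal elements. The total weight of such a graph can vary enormously between inputs. We normalise the weights separately for each input, and switch them on gradually. Preparing a state through slowly changing distributions is a known idea~\cite{AT,WA}, and so is starting a flow from a distribution~\cite{Bel13}. Two observations make them work here. First, the derivative of our distribution is carried by an explicit flow of small energy. Second, the preparation only has to succeed on negative inputs, because a positive input can be recognised from {\em any} state.

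The lower bound is an adversary argument with negative weights~\cite{HLS}. It measures knowledge by the eigenspaces of the Johnson scheme, as in~\cite{ASW,BR}. The idea of hiding one group of equal elements among many others, and the square-root recurrence it leads to, come from~\cite{Bel26}; see also~\cite{AKV}. Backgrounds made of groups of size $k-1$ appear in~\cite{PHD}, together with weights close to our $\sigma_0/\sigma_h$. To get the dependence on $k$, we add a second-moment estimate and a gradual cut-off of these weights.

\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:learning} introduces learning graphs with changing weights and converts them into algorithms. Section~\ref{sec:ready} fixes the parameters. The two halves of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:alg} and~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
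All asymptotic constants are absolute unless stated otherwise. Let $f\colon[m]^n\to\{0,1\}$. An input is {\em positive} if $f$ maps it to 1, and {\em negative} otherwise. An {\em assignment} is a map from a subset of $[n]$ to $[m]$, and $x_S$ is the restriction of $x$ to $S$. An assignment is a {\em 1-certificate} if no negative input extends it. A {\em tuple} of $x$ is a non-empty set of the form $\{j: x_j=v\}$.

A query applies the oracle $\ket{j}\ket{b}\mapsto\ket{j}\ket{b+x_j \bmod m}$ or its inverse, possibly controlled. Bounded error means error probability at most $1/3$.

\subsection{Adversary bound}
Let $\cD\subseteq[m]^n$, and let $A$ be a $\cD\times\cD$ matrix with zero diagonal. Define $\gamma(A)$ as the infimum of
\[
\Bigl(\max_x\sum_j\norm{u_{x,j}}^2\Bigr)^{1/2}\Bigl(\max_y\sum_j\norm{v_{y,j}}^2\Bigr)^{1/2}
\]
over all families of vectors such that
\[
A[x,y]=\sum_{j:\,x_j\ne y_j}\braket{u_{x,j}}{v_{y,j}}\qquad\text{for all }x,y\in\cD .
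\]
This is the filtered $\gamma_2$ norm of~\cite{LMRSS}. It is a norm, and $\gamma(A^*)=\gamma(A)$. We use the following theorem on state conversion.

\begin{thm}[\cite{LMRSS}]\label{thm:conversion}
Let $(\xi_x)_{x\in\cD}$ and $(\xi'_x)_{x\in\cD}$ be families of unit vectors with Gram matrices $G$ and $G'$, and let $\eps>0$. There is a unitary query algorithm that, on each $x\in\cD$, maps $\xi_x\otimes\ket0$ to within distance $\eps$ of $\xi'_x\otimes\ket0$. It makes $O(1+\gamma(G-G'))$ queries, where the constant depends only on $\eps$.
\end{thm}

\subsection{Johnson scheme}\label{sec:johnson}
This subsection is needed only for the lower bound. Let $\cK=\bigoplus_N\cK_N$, where $\cK_N$ has an orthonormal basis labelled by the $N$-subsets of $[n']$. Let $U\ket I=\sum_{j\notin I}\ket{I\cup\{j\}}$. A vector $\chi$ is {\em harmonic} if $U^*\chi=0$. Let $\cK_{N,h}$ be the image of the harmonic vectors of $\cK_h$ under $U^{N-h}$. It is standard that, for $N\le n'/2$, the space $\cK_N$ is the orthogonal sum of $\cK_{N,0},\dots,\cK_{N,N}$, and
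\begin{equation}\label{eqn:johnson}
U^*U=(N+1-h)(n'-N-h)\quad\text{on }\cK_{N,h}.
\end{equation}
Both facts follow by induction on $N$, since $U^*U-UU^*=n'-2N$ on $\cK_N$ and the harmonic vectors of $\cK_N$ form the orthogonal complement of $U\cK_{N-1}$.

Vectors in $\cK_{N,h}$ have {\em degree} $h$, and $H$ denotes the operator that multiplies them by $h$. The uniform superposition spans $\cK_{N,0}$. For $N+1\le n'/2$, let $W\colon\cK_N\to\cK_{N+1}$ be the isometry that is a positive multiple of $U$ on each $\cK_{N,h}$.

\section{Learning graphs with changing weights}\label{sec:learning}
\subsection{Definitions}
The vertices of our graph are all subsets of $[n]$. For $j\notin S$, the arc $(S,j)$ goes from $S$ to $S\cup\{j\}$ and is said to {\em load} $j$. A vertex $S$ is {\em accepting} for $x$ if $x_S$ is a 1-certificate.

A {\em weight function} $w$ gives each assignment a non-negative weight, and gives the empty assignment weight 1. Let $\cH$ be the space with an orthonormal basis labelled by all assignments. For an input $x$, put
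\[
Z_x=\sum_S w(x_S),\qquad \pi_x(S)=\frac{w(x_S)}{Z_x},\qquad
\psi_x=\sum_S\sqrt{\pi_x(S)}\,\ket{x_S}.
\]
Let $\cH_x\subseteq\cH$ be the span of those $\ket{x_S}$ that have positive weight.

\begin{definition}
A {\em flow} for $x$ is a complex function $p$ on the arcs, with $p(S,j)=0$ whenever $w(x_S)=0$. Its {\em energy} is $\sum_{S,j}|p(S,j)|^2/\pi_x(S)$, where $0/0=0$. Its net outflow at $S$ is
\[
\partial p(S)=\sum_{j\notin S}p(S,j)-\sum_{j\in S}p(S\setminus\{j\},j).
\]
The flow {\em drains} a vector $\xi=\sum_S\xi(S)\ket{x_S}\in\cH_x$ if $\partial p(S)=\xi(S)\sqrt{\pi_x(S)}$ for every non-accepting vertex $S$.
\end{definition}

\begin{definition}
A {\em schedule} is a family of weight functions $(w_s)_{s\in[0,1]}$ such that $w_0$ is supported on the empty assignment, and the corresponding vector $\psi_y(s)$ is continuously differentiable in $s$ for each negative $y$.
\begin{itemize}
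\item Its {\em negative energy} is at most $E_0$ if, for all negative $y$ and all $0<s\le1$, the derivative $\dot\psi_y(s)$ is drained by a flow of energy at most $E_0$, with respect to $w_s$.
\item Its {\em positive energy} is at most $E_1$ if, for all positive $x$, every unit vector in $\cH_x$ is drained by a flow of energy at most $E_1$, with respect to $w_1$.
\end{itemize}
\end{definition}

\subsection{Reduction to query algorithms}
We begin with a normalised form of the cut argument of~\cite{BL}. It needs no bound on the ratio $Z_x/Z_y$.

\begin{lem}\label{lem:cut}
Fix a weight function and an input $x$. If $\xi\in\cH_x$ is drained by a flow of energy $E$, then there are vectors $u_1,\dots,u_n\in\cH_x$ with $\sum_j\norm{u_j}^2=E$ such that
\begin{equation}\label{eqn:cut}
\braket{\xi}{\psi_y}=\sum_{j:\,x_j\ne y_j}\braket{u_j}{\psi_y}\qquad\text{for all negative }y .
\end{equation}
\end{lem}

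\begin{proof}
Let $u_j=\sum_{S}p(S,j)\,\pi_x(S)^{-1/2}\ket{x_S}$, where the sum is over the vertices of positive weight that do not contain $j$. Then $\sum_j\norm{u_j}^2=E$.

Fix a negative $y$. Put $J=\{j:x_j=y_j\}$ and $c=\sqrt{Z_x/Z_y}$. If $S\subseteq J$, then $S$ is not accepting, and $\braket{\psi_y}{x_S}=c\sqrt{\pi_x(S)}$. For all other $S$, this inner product is 0. Hence,
\[
\braket{\psi_y}{\xi}=c\sum_{S\subseteq J}\partial p(S)
=c\sum_{j\notin J}\sum_{S\subseteq J}p(S,j)=\sum_{j\notin J}\braket{\psi_y}{u_j}.
\]
The middle equality holds because arcs between subsets of $J$ cancel, and no arc enters this family of vertices from outside.
\end{proof}

\begin{thm}\label{thm:schedule}
If $f$ has a schedule with negative energy at most $E_0$ and positive energy at most $E_1$, then $f$ can be computed with bounded error in $O\bigl(\sqrt{n(1+E_0+E_1)}\bigr)$ queries.
\end{thm}

\begin{proof}
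We may assume $f$ is not constant. The algorithm has two stages.

{\em First stage.} Let $G_s$ be the Gram matrix of the vectors $\psi_y(s)$, with $y$ ranging over the negative inputs. Then $\dot G_s=A_s+A_s^*$, where $A_s[y,y']=\braket{\dot\psi_y(s)}{\psi_{y'}(s)}$. Take the vectors $u_{y,j}$ from Lemma~\ref{lem:cut}, and let $v_{y',j}=\psi_{y'}(s)$ for all $j$. They show that $\gamma(A_s)\le\sqrt{nE_0}$ for $s>0$. As $\gamma$ is a norm,
\[
\gamma(G_0-G_1)\le\int_0^1\gamma(\dot G_s)\,ds\le2\sqrt{nE_0}.
\]
The vector $\psi_y(0)=\ket\emptyset$ does not depend on $y$. Write $\psi_y=\psi_y(1)$. By Theorem~\ref{thm:conversion}, a unitary algorithm with $O(1+\sqrt{nE_0})$ queries produces a state within distance $1/10$ of $\psi_y\otimes\ket0$ on each negative $y$.

For a negative $y$, put $\xi_y=\psi_y\otimes\ket0$. For a positive $x$, let $\xi_x$ be whatever state this algorithm produces on $x$.

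{\em Second stage.} Fix a positive $x$, and let $\xi\in\cH$ be the component of $\xi_x$ in which the workspace is $\ket0$. Thus $\norm\xi\le1$, and $\braket{\xi_x}{\xi_y}=\braket{\xi}{\psi_y}$ for all negative $y$. Split $\xi$ into orthogonal parts,
\[
\xi=\xi'+\xi''+\sum\nolimits_j\xi^{(j)} .
\]
Here $\xi'\in\cH_x$. The vector $\xi''$ is supported on the restrictions of $x$ of weight 0, so it is orthogonal to every $\psi_y$. The vector $\xi^{(j)}$ is supported on the assignments whose first disagreement with $x$ is at position $j$, so it is orthogonal to $\psi_y$ whenever $x_j=y_j$.

Apply Lemma~\ref{lem:cut} to $\xi'$, and add $\xi^{(j)}$ to the resulting $u_j$. The new vectors satisfy~\eqref{eqn:cut} for $\xi$, and their squared norms sum to at most $E_1+1$.

Let $A[x,y]=\braket{\xi_x}{\xi_y}$ if $x$ is positive and $y$ is negative, and let all other entries of $A$ be 0. We have shown that $\gamma(A)\le\sqrt{n(E_1+1)}$. The Gram matrices of the families $\xi_x\otimes\ket0$ and $\xi_x\otimes\ket{f(x)}$, with $x\in[m]^n$, differ by $A+A^*$. So Theorem~\ref{thm:conversion} converts the first family into the second, to within distance $1/10$, in $O(\sqrt{n(E_1+1)})$ queries.

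After both stages, the state is within distance $1/5$ of a state whose answer qubit is $\ket{f(x)}$.
\end{proof}

\section{Fixing the parameters}\label{sec:ready}
From now on, $f$ is the $k$-distinctness function and $2\le k\le n/2$. Put
\[
\lambda=\lceil\log\log n\rceil,\qquad \ell=\min\{k-1,\lambda\},\qquad
\delta=n^{-2\kappa},\qquad \zeta=\delta^{2^{-\ell}} .
\]
Then $\ell\ge1$, $k=\ell+d$, and $T_*^2=d^{3/2}n^2\delta/k$. Both halves of the proof use the following estimates.

\begin{prp}\label{prp:est}
The parameters have these properties.
\begin{itemize}
\item[(a)] $\zeta\le2^{-1/4}$. If $d\ge2$, then also $\zeta\ge1/2$.
\item[(b)] $1/n\le\delta^{2-2^{-\ell}}\le2/n$.
\item[(c)] $k/d\le2^\ell$, \ $k\sqrt\delta/d=O(1)$, \ and \ $k\delta/\sqrt d=O(1)$.
\end{itemize}
\end{prp}

\begin{proof}
We have $1/n\le\delta\le n^{-1/2}$ and $2^\ell\le2\log n$. If $d\ge2$, then $\ell=\lambda$, and so $2^\ell\ge\log n$. This gives (a).

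The definition of $\kappa$ gives $\delta^{2-2^{1-k}}=1/n$. As $\ell\le k-1$, the first inequality in (b) follows, with equality if $d=1$. If $d\ge2$, then $\delta^{2-2^{-\ell}}=\delta^2/\zeta\le2/n$.

For (c), note that $k/d\le1+\ell\le2^\ell$. Hence $k\sqrt\delta/d\le(1+\lambda)n^{-1/4}$. Finally, $k\delta/\sqrt d\le(\sqrt d+\lambda)/\sqrt n$.
\end{proof}

\section{Algorithm for $k$-distinctness}\label{sec:alg}
This section proves the upper bound. We describe the schedule, construct a flow for each of the two energies, and then choose the weights.

\subsection{Intuition}
Under our distribution $\pi_x$, different tuples are loaded independently. Think of each tuple as being touched with a small probability $a$. A negative input has up to about $n/k$ tuples of size close to $k$. Switching on the weights moves amplitude $\sqrt a$ along a path of length about $k$ in each of them, at total energy about $na$. On a positive input, a unit of flow has to travel along one such path, at energy about $k/a$. The two are balanced when $a=\sqrt{k/n}$, which suggests $k^{1/4}n^{3/4}$ queries. For small $k$, one does better by making small groups of equal elements more likely than large ones, as in~\cite{BL}.

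\subsection{Description of the schedule}
Let $a_0=1$, and let $a_1,\dots,a_{k-1}$ be positive numbers, chosen in Section~\ref{sec:analysis}. Write $a_{>t}=\sum_{i=t+1}^{k-1}a_i$. Define
\[
w_s(\alpha)=\prod_{v\in[m]}\phi_s\bigl(|\alpha^{-1}(v)|\bigr),\qquad
\phi_s(t)=\begin{cases}
1,&t=0;\\
s^2a_t/\binom kt,&0<t<k;\\
0,&t\ge k.
\end{cases}
\]
Each entry of $\psi_y(s)$ is a monomial in $s$ divided by $\sqrt{Z_y}$, and $Z_y\ge1$ is a polynomial in $s$. Hence this is a schedule.

For a tuple of size $N$, we write $r_t=\binom Nt/\binom kt$. These numbers satisfy
\begin{equation}\label{eqn:ratio}
(k-t)\,r_{t+1}=(N-t)\,r_t .
\end{equation}
In particular, $r_t$ is non-increasing in $t$ if $N<k$, and non-decreasing if $N\ge k$.

\subsection{Flows}
\begin{lem}\label{lem:neg}
The negative energy of the schedule is at most
\[
E_0=\frac n{k^2}\sum_{t=0}^{k-2}\frac{a_{>t}^2}{a_t}.
\]
\end{lem}

\begin{proof}
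Fix a negative $y$ and $0<s\le1$. If $S$ is drawn from $\pi_y$, its intersections with different tuples are independent. Consider a tuple $I$ of size $N\le k-1$. The probability that $|S\cap I|=t$ is
\[
\nu_t=\binom Nt\frac{\phi_s(t)}{z},\qquad\text{where}\quad z=1+s^2\sum_{i=1}^Na_ir_i .
\]
Put $F_{-1}=0$. For $0\le t\le N$, put
\[
F_t=\frac12(\dot\nu_0+\dots+\dot\nu_t)=-\frac s{z^2}\sum_{i=t+1}^Na_ir_i .
\]
The second equality holds because the $\nu_i$ sum to 1 and the derivative of $s^2/z$ is $2s/z^2$. In particular, $F_N=0$. On the arcs that load elements of $I$, define
\[
p(S,j)=\pi_y(S)\,\frac{F_t}{(N-t)\,\nu_t},\qquad\text{where } t=|S\cap I| .
\]

We first check that $p$ drains $\dot\psi_y$. Write $\pi_y(S)=\pi'\nu_t/\binom Nt$, where $\pi'$ is the product of the factors of the other tuples. The arcs that load elements of $I$ carry $\pi'F_t/\binom Nt$ out of $S$, and $\pi'F_{t-1}/\binom Nt$ into $S$. They therefore contribute $\frac12\pi'\dot\nu_t/\binom Nt$ to $\partial p(S)$. Summing over the tuples and using the product rule, we get $\partial p(S)=\frac12\dot\pi_y(S)$. This equals $\sqrt{\pi_y(S)}$ times the derivative of $\sqrt{\pi_y(S)}$, as required.

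The energy on the arcs that load elements of $I$ is $\sum_{t<N}F_t^2/((N-t)\nu_t)$. We have $|F_t|\le s\,r_{t+1}a_{>t}/z^2$. Also, $\nu_t\ge s^2a_tr_t/z$, including for $t=0$. Using $z\ge1$ and~\eqref{eqn:ratio}, we obtain
\[
\frac{F_t^2}{(N-t)\nu_t}\le\frac{r_{t+1}^2}{(N-t)r_t}\cdot\frac{a_{>t}^2}{a_t}
=\frac{r_{t+1}}{k-t}\cdot\frac{a_{>t}^2}{a_t}.
\]
Since $N-1\le k-2$,
\[
r_{t+1}=\frac Nk\cdot\frac{\binom{N-1}t}{\binom{k-1}t}\le\frac Nk\cdot\frac{k-1-t}{k-1}\le\frac{N(k-t)}{k^2}.
\]
So the tuple $I$ contributes at most $NE_0/n$ to the energy. The sizes of the tuples sum to $n$.
\end{proof}

\begin{lem}\label{lem:pos}
The positive energy of the schedule is at most
\[
E_1=(1+a_{>0})\sum_{t=0}^{k-1}\frac1{(k-t)\,a_t}.
\]
\end{lem}

\begin{proof}
Fix a positive $x$, a tuple $I$ of size $N\ge k$, and a unit vector $\xi\in\cH_x$. Below, $S$ and $S'$ range over the vertices of positive weight.

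Starting from $S'$, load uniformly random new elements of $I$ until the vertex contains $k$ of them. The last vertex of this random path is accepting, and all the others have positive weight. Let $P(S',S)$ be the probability that the path visits $S$. For $t=|S\cap I|$ and $j\in I\setminus S$, define
\[
p(S,j)=\frac{F(S)}{N-t},\qquad F(S)=\sum_{S'}\xi(S')\sqrt{\pi_x(S')}\,P(S',S).
\]
Let $p$ vanish on all other arcs. Then $p$ is a linear combination of unit flows from the vertices $S'$ to accepting vertices, with coefficients $\xi(S')\sqrt{\pi_x(S')}$. Hence it drains $\xi$.

For each $i\le t$, the vertex $S$ can be reached from $\binom ti$ vertices $S'$ with $|S'\cap I|=i$. From each of them, this happens with probability $1/\binom{N-i}{t-i}$. As $\binom Nt\binom ti=\binom Ni\binom{N-i}{t-i}$ and $r_i\le r_t$,
\[
\sum_{S'}\pi_x(S')P(S',S)=\pi_x(S)\sum_{i=0}^t\frac{a_ir_i}{a_tr_t}\le\pi_x(S)\,\frac{1+a_{>0}}{a_t}.
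\]
By the Cauchy--Schwarz inequality, the energy on the arcs leaving $S$ is
\[
\frac{|F(S)|^2}{(N-t)\pi_x(S)}\le\frac{1+a_{>0}}{(k-t)a_t}\sum_{S'}|\xi(S')|^2P(S',S).
\]
For each $t$, a path visits at most one vertex $S$ with $|S\cap I|=t$. Summing over $S$ proves the lemma.
\end{proof}

The choice $a_t=1/\sqrt{n(k-t)}$ for $t\ge1$ already makes both energies $O(\sqrt{nk})$. This gives $O(k^{1/4}n^{3/4})$ queries for every $k$. The following choice is optimal in the whole range.

\subsection{Analysis of the energies}\label{sec:analysis}
Let $b=k/d^{3/2}$, so that $T_*^2=n^2\delta/b$. For $0\le t\le\ell$, put $\hat a_t=b\,2^{t-\ell}\delta^{1-2^{-t}}$. We choose
\[
a_t=\hat a_t\quad(1\le t\le\ell),\qquad\qquad
a_t=a_\ell\sqrt{\frac d{k-t}}\quad(\ell\le t\le k-1).
\]
The two formulas agree at $t=\ell$. By Proposition~\ref{prp:est}(c), $a_0=1\ge\hat a_0$.

\paragraph{Preliminary estimates}
The ratio $\hat a_{t+1}/\hat a_t$ equals $2\zeta^{2^{\ell-t-1}}$. It is always at most 2. By Proposition~\ref{prp:est}(a), it is at most $1/2$ when $t\le\ell-4$. Therefore
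\begin{equation}\label{eqn:geom}
\sum_{i=t}^\ell\hat a_i=O(\hat a_t)\qquad\text{and}\qquad\sum_{i=0}^\ell\frac1{a_i}=O\Bigl(\frac1{a_\ell}\Bigr).
\end{equation}
If $d=1$, then $a_{>\ell}=0$. If $d\ge2$, then $a_{>\ell}\le2da_\ell$ and $a_\ell=b\delta/\zeta\le2b\delta$. In both cases,
\begin{equation}\label{eqn:tail}
a_{>\ell}\le4db\delta\qquad\text{and}\qquad a_{>\ell}^2/a_\ell\le8d^2b\delta .
\end{equation}
Together with Proposition~\ref{prp:est}(c), these estimates give $a_{>0}=O(b\sqrt\delta+db\delta)=O(1)$.

\paragraph{Positive energy}
By~\eqref{eqn:geom}, the terms with $t<\ell$ in Lemma~\ref{lem:pos} sum to $O(1/a_\ell)$. The remaining terms sum to $a_\ell^{-1}\sum_{i=1}^d(di)^{-1/2}\le2/a_\ell$. Proposition~\ref{prp:est}(b) gives $1/a_\ell\le n\delta/b$. Hence $E_1=O(n\delta/b)$. As $a_\ell=O(1)$, we also have $n\delta/b=\Omega(1)$.

\paragraph{Negative energy}
For $t<\ell$, we have $a_{>t}=O(\hat a_{t+1})+a_{>\ell}$ and $\hat a_{t+1}^2/\hat a_t=2^{t+2-\ell}b\delta$. For $t\ge\ell$, we have $a_{>t}\le a_{>\ell}$ and $a_t\ge a_\ell$. By~\eqref{eqn:geom} and~\eqref{eqn:tail},
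\[
\sum_{t=0}^{k-2}\frac{a_{>t}^2}{a_t}
=O\Bigl(\sum_{t<\ell}\frac{\hat a_{t+1}^2}{\hat a_t}+a_{>\ell}^2\sum_{t=0}^{k-2}\frac1{a_t}\Bigr)
=O\Bigl(b\delta+\frac{d\,a_{>\ell}^2}{a_\ell}\Bigr)=O(d^3b\delta).
\]
Since $d^3b=k^2/b$, Lemma~\ref{lem:neg} gives $E_0=O(n\delta/b)$.

Theorem~\ref{thm:schedule} now yields an algorithm with $O(\sqrt{n^2\delta/b})=O(T_*)$ queries. This proves the upper bound in Theorem~\ref{thm:main}.

\section{Lower bound for $k$-distinctness}\label{sec:lower}
We hide one tuple among many tuples of size $k-1$. We first show that, on negative inputs, a short algorithm puts little weight on high degrees with respect to this tuple. We then show that such weight is needed to tell whether the tuple has size $k-1$ or $k$.

\subsection{Hard inputs}
Assume $m\ge3n/k$, and let $q=\lfloor n/(2k)\rfloor\ge n/(4k)$. Fix a {\em default string} that avoids the values in $[q]$ and uses every other value at most $k-1$ times. It exists because $q+\lceil n/(k-1)\rceil\le3n/k$.

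Overwriting an arbitrary set of positions of this string with the value 1 embeds the threshold function ``at least $k$ of $n$ bits are set''. That function requires $\Omega(\sqrt{k(n-k+1)})$ queries~\cite{BBCMW}. As $T_*\le n$, this settles the case $k>n/8$. So assume $k\le n/8$.

A {\em background} $\omega$ consists of a value $v\in[q]$ and of pairwise disjoint $(k-1)$-subsets $I_{v'}\subseteq[n]$, one for each $v'\in[q]\setminus\{v\}$. It leaves $n'=n-(q-1)(k-1)\ge n/2$ positions free. We identify them with $[n']$ in increasing order. Note that
\begin{equation}\label{eqn:room}
n'\ge4k,\qquad\text{and}\qquad n'-2h\ge n/4\quad\text{for all }h\le k .
\end{equation}
For $I\subseteq[n']$, the input $x(\omega,I)$ has the value $v'$ on each $I_{v'}$, the value $v$ on $I$, and default values elsewhere. It is negative if $|I|=k-1$, and positive if $|I|=k$.

Fix a bounded-error algorithm with $T$ queries, with its measurement deferred to the end. Let $\varphi_\tau(x)$ be its state just before query $\tau+1$, and let $\varphi_T(x)$ be its final state. Define $\Psi^-_\tau$ and $\Psi^+_\tau$ as the normalisations of
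\[
\sum_{\omega,I}\ket\omega\ket I\ket{\varphi_\tau(x(\omega,I))},
\]
where the sum is over $|I|=k-1$ and over $|I|=k$, respectively. The middle register is the space $\cK$ of Section~\ref{sec:johnson}.

For $j\in[n']$, let $D_j^1$ and $D_j^0$ project $\cK$ onto the sets with $j\in I$ and with $j\notin I$. Let $P_j$ project onto the states in which the index register of the algorithm points to the $j$-th free position of $\omega$. The projectors $P_j$ are mutually orthogonal, and they commute with all operators on $\cK$.

For $|I|=k-1$, a uniformly random pair $(\omega,I)$ is the same as a uniformly random family of $q$ disjoint sets together with an independent uniform $v\in[q]$. The input depends only on the family. So the queried position lies in $I$ with probability at most $1/q$, that is,
\begin{equation}\label{eqn:hide}
\sum_j\norm{D_j^1P_j\Psi^-_\tau}^2\le\frac{4k}n .
\end{equation}

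\subsection{Effect of one query}
\begin{lem}\label{lem:query}
Let $\Psi'$ be $\Psi^-$ or $\Psi^+$, and let $\Gamma$ be an operator on $\cK$. When $\tau$ increases by 1, the number $\braket{\Psi'_\tau}{\Gamma\Psi^-_\tau}$ changes by at most
\[
2\sum_j\Bigl(\norm{D_j^1P_j\Psi'_\tau}\,\norm{D_j^1\Gamma D_j^0P_j\Psi^-_\tau}
+\norm{D_j^1\Gamma^*D_j^0P_j\Psi'_\tau}\,\norm{D_j^1P_j\Psi^-_\tau}\Bigr).
\]
\end{lem}

\begin{proof}
Input-independent unitaries do not change this number. Neither does the part of the query that addresses non-free positions. The rest of the number is the sum of the terms $\braket{D_j^{c}P_j\Psi'_\tau}{\Gamma D_j^{c'}P_j\Psi^-_\tau}$ over $j\in[n']$ and $c,c'\in\{0,1\}$.

On the range of $D_j^cP_j$, the query acts as a unitary that depends only on $\omega$, $j$ and $c$, and does not touch $\cK$. Hence the terms with $c=c'$ do not change. Each of the other two terms is bounded by the corresponding product of norms, both before and after the query.
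\end{proof}

\paragraph{Blocks}
To apply the lemma, we split $\cK_N$, for $N\le k$, into subspaces of dimension at most 2. Fix $j$ and write $\cK=\cK'\otimes\mathbb C^2$. Here $\cK'$ is the analogous space for $[n']\setminus\{j\}$, with operator $U'$, and the qubit records whether $j\in I$. Then $U=U'\otimes\mathrm{Id}+\mathrm{Id}\otimes\ket1\langle0|$.

For each $h\le k$, choose an orthonormal basis of the harmonic vectors in $\cK'_h$. For a basis vector $\chi$, let $\chi_N$ be the normalisation of $U'^{\,N-h}\chi$, and put
\[
e_N^0=\chi_N\otimes\ket0\quad(N\ge h),\qquad e_N^1=\chi_{N-1}\otimes\ket1\quad(N>h).
\]
We call the span of the vectors coming from one $\chi$ an {\em $h$-block}. Taken over all blocks, the vectors $e_N^0$ and $e_N^1$ form an orthonormal basis of $\cK_N$. With $A=N-h$ and $B=n'-N-h$, put
\[
g_N=\frac{\sqrt B\,e_N^0+\sqrt A\,e_N^1}{\sqrt{n'-2h}}\quad(N\ge h),\qquad
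g'_N=\frac{-\sqrt A\,e_N^0+\sqrt B\,e_N^1}{\sqrt{n'-2h}}\quad(N>h).
\]

\begin{lem}\label{lem:block}
In an $h$-block, $g_N$ has degree $h$ and $g'_N$ has degree $h+1$. Moreover, $Wg_N=g_{N+1}$ and $Wg'_N=g'_{N+1}$ for $N<k$.
\end{lem}

\begin{proof}
Equation~\eqref{eqn:johnson}, applied to $\cK'$, gives
\[
Ue_N^0=\sqrt{(A+1)(B-1)}\;e_{N+1}^0+e_{N+1}^1,\qquad Ue_N^1=\sqrt{AB}\;e_{N+1}^1 .
\]
It follows that $Ug_N=\sqrt{(A+1)B}\,g_{N+1}$ and $Ug'_N=\sqrt{A(B-1)}\,g'_{N+1}$. The vector $g_h=\chi\otimes\ket0$ is harmonic. So is $g'_{h+1}$, because $U^*e_{h+1}^0=\sqrt{n'-2h-1}\,e_h^0$ and $U^*e_{h+1}^1=e_h^0$.
\end{proof}

We use the following consequence twice. Let $\vartheta$ be a non-negative non-decreasing function. Suppose an operator $X$, defined on $\cK_{k-1}$, maps each block into itself and has squared norm at most $\vartheta(h)$ on every $h$-block. Since all degrees in an $h$-block are at least $h$,
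\begin{equation}\label{eqn:monotone}
X^*X\preceq\vartheta(H).
\end{equation}

\subsection{Degrees on negative inputs}
Put $\eta=16T/n$ and $\beta=\eta^2kd$. For a non-negative function $\theta$ on $\{0,\dots,k-1\}$, define
\[
M(\theta)=\max_{0\le\tau\le T}\braket{\Psi^-_\tau}{\theta(H)\Psi^-_\tau}.
\]
We write $M_t$ for $M(1_{h\ge t})$.

\begin{lem}\label{lem:growth}
Let $\theta$ and $\vartheta$ be non-negative, with $\theta(0)=0$ and $\vartheta$ non-decreasing. If $(k-h)(\theta(h+1)-\theta(h))^2\le\vartheta(h)$ for all $h\le k-2$, then $M(\theta)\le\eta\sqrt{kM(\vartheta)}$.
\end{lem}

\begin{proof}
Let $\Gamma=\theta(H)$ on $\cK_{k-1}$, and $X=D_j^1\Gamma D_j^0$. The operator $X$ vanishes on $(k-1)$-blocks. By Lemma~\ref{lem:block}, its only possibly non-zero entry in any other $h$-block is
\[
\braket{e_{k-1}^1}{\Gamma e_{k-1}^0}=\bigl(\theta(h)-\theta(h+1)\bigr)\frac{\sqrt{AB}}{n'-2h}.
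\]
Here $A\le k-h$ and $B\le n'-2h$. So~\eqref{eqn:room} and~\eqref{eqn:monotone} give $X^*X\preceq\frac4n\vartheta(H)$.

By Lemma~\ref{lem:query}, the Cauchy--Schwarz inequality and~\eqref{eqn:hide}, one query changes $\braket{\Psi^-_\tau}{\Gamma\Psi^-_\tau}$ by at most $4\sqrt{4k/n}\,\sqrt{4M(\vartheta)/n}$. The initial value is 0, because $\Psi^-_0$ has degree 0.
\end{proof}

\begin{cor}\label{cor:degrees}
Let $d'=\lceil d/2\rceil$. Then
\[
M(h)\le\eta k\qquad\text{and}\qquad M_{k-d'}=O\bigl((\beta+\beta^{1-2^{-\ell}})/d^2\bigr).
\]
\end{cor}

\begin{proof}
For the first bound, take $\theta(h)=h$ and $\vartheta=k$.

Next take $\theta=1_{h\ge t+1}$ and $\vartheta=(k-t)1_{h\ge t}$. This gives $M_{t+1}\le\sqrt{\eta^2k(k-t)M_t}$. Since $M_0=1$ and $d+i\le2^id$,
\[
M_\ell\le\prod_{i=1}^\ell\bigl(\eta^2k(d+i)\bigr)^{2^{-i}}\le\prod_{i=1}^\ell(2^i\beta)^{2^{-i}}\le4\beta^{1-2^{-\ell}} .
\]
If $d=1$, then $k-d'=\ell$ and we are done.

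Otherwise, take $\theta(h)=(h-\ell)^2\,1_{h\ge\ell}$ and $\vartheta=d\,(8\theta+2\cdot1_{h\ge\ell})$. The lemma gives $M(\theta)^2\le\beta\,(8M(\theta)+2M_\ell)$, whence $M(\theta)=O(\beta+M_\ell)$. For $h\ge k-d'$, we have $h-\ell\ge\lfloor d/2\rfloor\ge d/3$. Thus $M_{k-d'}\le9M(\theta)/d^2$.
\end{proof}

\subsection{The adversary matrix}
For $0\le h\le k$, put
\[
\sigma_h=\sqrt{(k-h)(n'-k+1-h)},\qquad \mu_h=\min\Bigl\{1,\frac{k-h}{d'}\Bigr\}.
\]
From now on, $\theta(h)=\mu_h\sigma_0/\sigma_h$ for $h<k$, and $\theta(k)=0$. Our adversary matrix is
\[
\Gamma=W\theta(H)\colon\cK_{k-1}\to\cK_k .
\]

\begin{lem}\label{lem:gamma}
Let $\eps=\frac1d\sqrt{k/n}$. The following hold for every $j$.
\begin{itemize}
\item[(a)] The operator $X=D_j^1\Gamma D_j^0$ satisfies $X^*X\preceq(8\eps)^2\,1_{H\ge k-d'}$.
\item[(b)] $\norm{D_j^0\Gamma D_j^1}\le24\eps$.
\item[(c)] $(\theta(h)-1)^2\le8h/d$ for $0\le h<k$.
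\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:block}, in an $h$-block, $\Gamma$ maps $g_{k-1}$ to $\theta(h)g_k$ and $g'_{k-1}$ to $\theta(h+1)g'_k$. Hence
\begin{align*}
\braket{e_k^1}{\Gamma e_{k-1}^0}&=\frac{\theta(h)\sigma_h-\theta(h+1)\sigma_{h+1}}{n'-2h}&&(h\le k-1),\\
\braket{e_k^0}{\Gamma e_{k-1}^1}&=\frac{\theta(h)\sigma_{h+1}-\theta(h+1)\sigma_h}{n'-2h}&&(h\le k-2).
\end{align*}
By~\eqref{eqn:room} and $\sigma_0\le\sqrt{kn}$, we have $\sigma_0/(d'(n'-2h))\le8\eps$.

The first numerator is $\sigma_0(\mu_h-\mu_{h+1})$. It equals $\sigma_0/d'$ for $h\ge k-d'$, and 0 otherwise. Now (a) follows from~\eqref{eqn:monotone}.

Write $i=k-h$ and $L=n'-2k+1\ge k$, so that $\sigma_h^2=i(L+i)$. For $i\ge2$, the ratio $\rho=\sigma_{h+1}/\sigma_h$ lies between $1-1/i$ and 1. The second numerator is $\sigma_0(\mu_h\rho-\mu_{h+1}/\rho)$, and
\[
\Bigl|\mu_h\rho-\frac{\mu_{h+1}}\rho\Bigr|
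\le(\mu_h-\mu_{h+1})+\mu_{h+1}\Bigl(\frac1\rho-\rho\Bigr)
\le\frac1{d'}+\frac{i-1}{d'}\cdot\frac2{i-1}=\frac3{d'} .
\]
This proves (b).

For (c), suppose first that $h\le k/2$. Then $\mu_h=1$ and $1\le\theta(h)\le k/i$. So $0\le\theta(h)-1\le2h/k\le1$, and $(\theta(h)-1)^2\le2h/d$. If $h>k/2$, then $\theta(h)^2\le(2k/i)\mu_h\le2k/d'\le8h/d$, and also $1\le2h/d$. The claim follows because $(\theta(h)-1)^2\le\max\{\theta(h)^2,1\}$.
\end{proof}

\paragraph{Completing the proof}
Let $R_\tau=\braket{\Psi^+_\tau}{\Gamma\Psi^-_\tau}$. Since $\theta(0)=1$ and $W$ maps the uniform superposition to the uniform superposition, $R_0=1$.

The final measurement commutes with the isometry $W$. If $p_+,p_-\le1/3$ are the error probabilities on $\Psi^+_T$ and $\Psi^-_T$, then
\[
|\braket{\Psi^+_T}{W\Psi^-_T}|\le\sqrt{(1-p_+)p_-}+\sqrt{p_+(1-p_-)}\le\frac{2\sqrt2}3 .
\]
By Lemma~\ref{lem:gamma}(c) and Corollary~\ref{cor:degrees}, $\norm{(\Gamma-W)\Psi^-_T}^2\le8\eta k/d$. Hence $|R_T|\le2\sqrt2/3+\sqrt{8\eta k/d}$.

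Now combine Lemma~\ref{lem:query} with parts (a) and (b) of Lemma~\ref{lem:gamma}, the Cauchy--Schwarz inequality and~\eqref{eqn:hide}. We get
\[
|R_{\tau+1}-R_\tau|\le16\eps\sqrt{M_{k-d'}}+96\eps\sqrt{k/n}.
\]
Sum this over the $T=\eta n/16$ queries. Since $(\eta n\eps)^2=n\beta/d^3$, Corollary~\ref{cor:degrees} yields
\begin{equation}\label{eqn:final}
1-\frac{2\sqrt2}3\le\sqrt{\frac{8\eta k}d}+\frac{6\eta k}d
+O\Biggl(\sqrt{\frac{n\,(\beta^2+\beta^{2-2^{-\ell}})}{d^5}}\Biggr).
\end{equation}

Suppose that $16T\le cT_*$ for some $0<c\le1$. Then $\eta^2\le c^2d^{3/2}\delta/k$ and $\beta\le c^2d^{5/2}\delta$. By Proposition~\ref{prp:est},
\[
\Bigl(\frac{\eta k}d\Bigr)^2\le\frac{c^2k\delta}{\sqrt d}=O(c^2),\qquad
\beta^2+\beta^{2-2^{-\ell}}\le2c^2d^5\delta^{2-2^{-\ell}}\le\frac{4c^2d^5}n .
\]
So the right-hand side of~\eqref{eqn:final} is $O(\sqrt c)$. This is a contradiction when $c$ is a sufficiently small absolute constant. Thus $T=\Omega(T_*)$, and Theorem~\ref{thm:main} is proved.

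\section{Summary}
We have determined the quantum query complexity of $k$-distinctness, up to an absolute constant, for all $2\le k\le n/2$. The algorithm makes no assumption on the multiplicities in the input.

The result concerns queries only. The unitaries supplied by Theorem~\ref{thm:conversion} need not be efficient. Can the same bound be achieved in time, up to logarithmic factors, as it is in~\cite{JZ} for fixed $k$?

By~\cite{BBCMW}, our algorithm also bounds the approximate degree of $k$-distinctness by $O(T_*)$. Our lower bound does not apply to polynomials. Is the approximate degree $\Theta(T_*)$ as well?

\end{document}
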